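# Quasi-periodic gravity water waves with non-constant vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, space periodic, time quasi-periodic traveling waves of the two-dimensional free boundary Euler equations with gravity, whose vorticity has a nowhere vanishing gradient. They are nonlinear superpositions of finitely many waves of Gerstner type, and no fluid particle drifts. They exist for any finite set of positive wave numbers, almost every finite depth, and a set of small amplitudes of asymptotically full measure.

## 1. Introduction and main result

The first exact water wave, found by Gerstner [Ge] in 1802, is rotational. Its vorticity varies with depth and each particle runs along a closed orbit. Finite depth analogues, and many other steady waves with vorticity, have been constructed since then [DJ, CS].

Much less is known about waves that are not steady in any moving frame. KAM methods have produced time quasi-periodic water waves but, as far as we know, only with zero or constant vorticity; see the survey [Be]. In those cases the equations reduce to a system on the free surface. In all other cases the vorticity is a further unknown, transported in the bulk of the fluid. In particular, it has remained open whether several waves of Gerstner type can be superposed into an exact solution, although such sums have been used to model the sea since Pierson [Pi].

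We prove that in finite depth they can.

**The water waves equations.** We set gravity equal to one and use Lagrangian labels $(a,b)\in\mathbb R\times I$, where $I=[-h,0]$. The particle position $\mathbf X=(X,Y)(t,a,b)$ and the pressure $p$ satisfy
$$
(\mathbf X_{tt}+(0,1))\cdot d\mathbf X=-dp,\qquad \det D\mathbf X=1,\qquad p|_{b=0}=0,\qquad Y|_{b=-h}=-h, \tag{1.1}
$$
where $d$ is the differential in $(a,b)$. The free surface is the image of $b=0$.

**Linear water waves.** Let $\Omega_j=\sqrt{|j|\tanh(h|j|)}$. Fix $\nu\ge2$ and integers $1\le k_1<\dots<k_\nu$, and put
$$k=(k_1,\dots,k_\nu),\qquad \omega^0=(\Omega_{k_1},\dots,\Omega_{k_\nu}).$$
For $\xi\in(0,\infty)^\nu$ and $\theta=ka-\omega^0t$, the displacement
$$
\mathbf X_1(\theta,b)=\sum_{i=1}^\nu\frac{\sqrt{\xi_i}}{\sinh k_ih}\big(-\cosh k_i(b+h)\sin\theta_i,\ \sinh k_i(b+h)\cos\theta_i\big) \tag{1.2}
$$
solves the linearization of (1.1) at rest.

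**Main result.**

**Theorem 1.1 (Quasi-periodic rotational waves).** *For almost every $h>0$ the following holds. Let $\Xi\subset(0,\infty)^\nu$ be a compact box. For small $\varepsilon>0$ there are compact sets $\mathcal C_\varepsilon\subset\Xi$, with $|\Xi\setminus\mathcal C_\varepsilon|\to0$ as $\varepsilon\to0$, such that for each $\xi\in\mathcal C_\varepsilon$:*

1. *The equations (1.1) have a $C^\infty$ solution*
$$\mathbf X=(a,b)+\varepsilon\mathbf X_1(\theta,b)+\varepsilon^2\mathbf X_2(\theta,b),\qquad \theta=ka-\omega t,$$
*where $\omega=\omega^0+O(\varepsilon^2)$ is Diophantine and $\mathbf X_2$ is bounded in each $C^r(\mathbb T^\nu\times I)$, uniformly in $\varepsilon,\xi$.*

2. *Its vorticity is a function $\gamma(b)$ of the label $b$, and in each $C^r(I)$*
$$
\gamma(b)=\varepsilon^2\sum_{i=1}^\nu\xi_i\Omega_{k_i}k_i^2\,\frac{\sinh 2k_i(b+h)}{\sinh^2k_ih}+O(\varepsilon^3). \tag{1.3}
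$$
*In particular $\gamma'>0$ on $I$.*

We add some comments.

1) The free surface is a graph $\varepsilon\sum_i\sqrt{\xi_i}\cos(k_ix-\omega_it)+O(\varepsilon^2)$. The speeds $\omega_i/k_i$ are distinct, so it is not steady in any moving frame.

2) Each particle moves quasi-periodically and stays within $O(\varepsilon)$ of its label. The heuristic reason for imposing zero drift is that a drift varying with $b$ would cross a dense set of resonances, where the level lines of the vorticity should break up.

3) For any smooth $V$, adding the third coordinate $Z=c+tV(b)$ gives a three-dimensional solution. So these waves also travel across an arbitrary smooth shear current, at right angles to it.

4) The vorticity is not prescribed: it is determined together with the wave. We do not treat infinite depth, or waves running in opposite directions.

5) Three difficulties are absent for constant vorticity.

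- For each wave number, the gradient $\gamma'$ carries infinitely many *slow modes*, whose frequencies accumulate at zero. Since $\gamma'>0$, we can collect them in self-adjoint Hilbert–Schmidt blocks, which need not be diagonalized.
- The wave $k_i$, its reflection $-k_i$ and the slow modes of wave number $2k_i$ resonate at every depth, and conservation of momentum allows this resonance. The reflected mode and the slow modes have the same Krein sign, so we put them in one block (Section 8.1).
- Zero drift is an infinite-dimensional constraint. We solve it by varying the profile $\gamma$ (Section 9).

**Literature.**

(i) *Rotational waves.* For steady waves see [DJ, CS]. Formal Lagrangian expansions are in [Mi, Pi, NCG], and lifespan bounds in the presence of vorticity are in [GP]. Nilsson, Wahlén and Weber [NWW] construct steady three-dimensional waves with the same Diophantine direction on all invariant tori. They use anisotropic spaces of the kind we use in Section 3.

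(ii) *Unsteady waves with zero or constant vorticity.* Time periodic standing waves were obtained in [PT, IPT], and quasi-periodic ones in [BM, BBHM]. The results closest to ours are those of Berti, Franzoi and Maspero [BFM1, BFM2], on quasi-periodic traveling waves with constant vorticity. See also [FG, FMT] for irrotational traveling waves.

(iii) *Flows without a free surface.* Quasi-periodic Euler flows are built by gluing localized solutions in [CF, EPT]. KAM theorems with normal frequencies accumulating at a finite point are proved in [Yu] and, for Rossby waves, in [GZ].

We use the following known techniques: momentum preserving operators [BFM1]; the depth as a parameter, and reduction in decreasing orders [BBHM, BM]; the isotropic frame of Berti and Bolle [BB]; Wahlén's variable [Wa]; and non-diagonal Hermitian normal forms [EK]. Lemma 2.2 is a form of the Lagrangian linearization in [Li].

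**Notation.** By scaling we assume $\gcd(k_1,\dots,k_\nu)=1$. On functions of $\theta\in\mathbb T^\nu$ we write
$$\partial_a=k\cdot\partial_\theta,\qquad \partial_t=-\omega\cdot\partial_\theta,\qquad D=-i\partial_a .$$
The $\theta$-average of a function $f$ is $\langle f\rangle$, and its $a$-average is the projection onto the modes with $k\cdot\ell=0$. For indices, $\langle\ell\rangle=\max(1,|\ell|)$. "Even" and "odd" refer to $\theta\mapsto-\theta$. The standard basis of $\mathbb Z^\nu$ is $e_1,\dots,e_\nu$.

## 2. Lagrangian formulation and linearization

### 2.1. A generating function

Let $S(\theta,b)$ be small, real and odd, with $S(\cdot,-h)=0$. Define $\vartheta(\theta,b)$ and $\mathbf X$ by
$$
\theta=\vartheta+kS_b(\vartheta,b),\qquad X=a-S_b(\vartheta,b),\qquad Y=b+(k\cdot\partial S)(\vartheta,b). \tag{2.1}
$$
Then $\vartheta=kX-\omega t$. In the coordinates $(X,b)$ we have $\partial_Xa=\partial_bY$, so $\det D\mathbf X=1$. Also $Y=-h$ on the bottom.

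Introduce the one-forms
$$\mathsf u=\mathbf X_t\cdot d\mathbf X,\qquad \mathsf e=\partial_t\mathsf u-d\big(\tfrac12|\mathbf X_t|^2-Y\big)=\mathsf e^1da+\mathsf e^2db .$$
The form $\mathsf e$ is the left side of the first equation in (1.1). The vorticity $\Gamma$ is given by $d\mathsf u=\Gamma\,da\wedge db$, that is,
$$\Gamma=\mathbf X_{ta}\cdot\mathbf X_b-\mathbf X_{tb}\cdot\mathbf X_a .$$
Put
$$
\gamma=\langle\Gamma\rangle,\qquad F(S,\omega)=(F_1,F_2):=(\Gamma-\gamma,\ \mathsf e^1|_{b=0}).
$$
Then $F_1$ is even with zero average, and $F_2$ is odd.

**Lemma 2.1.** *If $F(S,\omega)=0$, then (2.1) solves (1.1).*

*Proof.* We have $d\mathsf e=\partial_t\Gamma\,da\wedge db=0$ and $\mathsf e^1|_{b=0}=0$. Hence $p=\int_b^0\mathsf e^2\,db$ satisfies $dp=-\mathsf e$. ∎

### 2.2. The linearized equations

Set
$$G=(D\mathbf X^TD\mathbf X)^{-1},\qquad A=\mathsf e^2|_{b=0},\qquad \gamma_0=\gamma(0),\qquad m=\langle\sqrt A\rangle .$$
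Note that $\det G=1$. Let $\partial_nu=(G^{ab}u_a+G^{bb}u_b)|_{b=0}$.

**Lemma 2.2 (Linearization).** *Given a variation $(\delta S,\delta\omega)$, let*
$$f=\delta S(\vartheta,b),\qquad \hat f_i=(\partial_iS)(\vartheta,b),\qquad u=\partial_tf-\textstyle\sum_i\delta\omega_i\hat f_i .$$
*Then, with the second identity evaluated at $b=0$,*
$$
\begin{aligned}
\delta\Gamma&=\operatorname{div}(G\nabla u)+\gamma'f_a+\big[f_a\partial_bF_1-f_b\partial_aF_1\big],\\
\delta F_2&=-\partial_t\partial_nu+\textstyle\sum_i\delta\omega_i\,\partial_n\partial_t\hat f_i-\gamma_0u_a+\partial_a(Af_a)-\big[F_1u_a+f_a\partial_tF_1+\partial_a(F_2f_b)\big].
\end{aligned} \tag{2.2}
$$

*Proof.* First let $\delta\omega=0$. Differentiating (2.1) gives $\delta\mathbf X=D\mathbf X\,\mathsf w$ with $\mathsf w=(-f_b,f_a)$. Let $\mathsf w_t^\flat=(D\mathbf X\,\mathsf w_t)\cdot d\mathbf X$. Then
$$\delta\mathsf u=\mathcal L_{\mathsf w}\mathsf u+\mathsf w_t^\flat,\qquad (\delta-\mathcal L_{\mathsf w})\big(\tfrac12|\mathbf X_t|^2-Y\big)=\mathsf u(\mathsf w_t).$$
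By Cartan's formula,
$$\delta\mathsf e=d(\mathsf e(\mathsf w))+\iota_{\mathsf w}d\mathsf e+\iota_{\mathsf w_t}d\mathsf u+\partial_t\mathsf w_t^\flat .$$
Since $\det G=1$, we have $d\mathsf w_t^\flat=\operatorname{div}(G\nabla f_t)\,da\wedge db$, and the $da$-component of $\mathsf w_t^\flat$ at $b=0$ is $-\partial_nf_t$. This gives (2.2).

For $\delta\omega\ne0$, apply the same identities to $f-t\sum_i\delta\omega_i\hat f_i$, with $\theta=\theta_0+ka-\omega t$ and $\theta_0$ arbitrary. Then set $t=0$. ∎

## 3. Functional setting

In Section 4 we fix Diophantine constants $\upsilon>0$ and $\tau\in\mathbb N$. The letter $\sigma$ denotes a loss of derivatives. It is increased finitely many times and depends only on $k$ and $h$.

All objects may depend on a point of a metric space $\mathcal P$. *Every norm then means its supremum over $\mathcal P$ plus its Lipschitz seminorm.*

### 3.1. Anisotropic Sobolev spaces

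Let $|\cdot|_s$ be the $H^s(\mathbb T^\nu)$ norm of a function with values in a Hilbert space, for example $L^2(I)$. With $\mu=\tau+2$, put
$$\|f\|_s=|f|_s+\|f\|_{L^2(\mathbb T^\nu;H^{s/\mu}(I))}.$$
Thus one $b$-derivative counts as $\mu$ derivatives in $\theta$.

Extension in $b$ and the Fourier transform give the interpolation inequalities and the usual smoothing operators $\Pi_K$, which preserve reality and parity. They also give
$$\|cf\|_s\le C_s(\|c\|_\sigma\|f\|_s+\|c\|_{s+\sigma}\|f\|_0).$$
Up to a fixed loss, these norms are equivalent to $\max_{|\alpha|+\mu n\le s}\sup|\partial_\theta^\alpha\partial_b^nf|$. The Faà di Bruno formula and interpolation therefore apply as in [Ha, Part II]. They show that the following are smooth tame maps: composition with a smooth function, and composition with or inversion of a near-identity map $\theta\mapsto\theta+kc(\theta,b)$. Hence $F$, $G$, $A$ and $\gamma$ are smooth tame functions of $(S,\omega)$.

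If $|\omega\cdot\ell|\ge c|\ell|^{-\tau}$ for $\ell\neq0$, then $\partial_t^{-1}$ loses $2\tau+1$ derivatives in the Lipschitz norms. We define it to be zero on the mode $\ell=0$.

Our coefficients will depend on an unknown $U$ with $\|U\|_\sigma\le2$. We write $Q=O(\delta)$ if
$$\|Q\|_s\le C_s\delta(1+\|U\|_{s+\sigma})\quad\text{for all } s.$$
A linear map $g\mapsto z$ is *tame* if
$$\|z\|_s\le C_s(\|g\|_{s+\sigma}+\|U\|_{s+\sigma}\|g\|_\sigma)\quad\text{for all } s.$$
It is *$\theta$-tame* if this holds with $z$ and $g$ measured in the norms $|\cdot|_s$.

### 3.2. A weight

For an integer $s\ge1$ let
$$W(\ell)=(1+|\ell|/\Lambda)^s,\qquad \Lambda^s=\Lambda_s^s\,(1+\|U\|_{s+\sigma}),$$
where $\Lambda_s\ge s^2$ is a large constant. For $s=0$ let $W=1$. Then
$$W(\ell+\ell')\le W(\ell)W(\ell'),\qquad W(\ell)\le e+C_s(|\ell|/\Lambda)^s.$$
Given $p$ and finitely many quantities $Q=O(\delta)$, we can therefore choose $\Lambda_s$ so that
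$$\sum_\ell W(\ell)\langle\ell\rangle^p\|Q_\ell\|\le C\delta,\qquad C\text{ independent of }s .$$

Let $Y_{p,r}$ be the $\ell^2$ space of Fourier coefficients with weight $W(\ell)\langle\ell\rangle^p\langle k\cdot\ell\rangle^r$. If for some fixed $p$ and each $s$ a linear map $Y_{p,0}\to Y_{0,0}$ has norm at most $C$, then it is $\theta$-tame. In this way tame estimates follow from Banach space estimates, under a smallness condition independent of $s$.

### 3.3. Momentum preserving operators

We consider operators of the form
$$R(ze^{i\ell'\cdot\theta})=\sum_\ell r_\ell(k\cdot\ell')z\,e^{i(\ell+\ell')\cdot\theta},$$
where the $r_\ell(j)$ are bounded operators between Hilbert spaces. The symbol is $r(\theta,j)=\sum_\ell r_\ell(j)e^{i\ell\cdot\theta}$. The harmonic $\ell$ sends the wave number $j$ to $j+k\cdot\ell$.

With $\Delta$ the difference operator in $j$, put
$$|R|_{d,p,n}=\sum_{i\le n}\sum_\ell W(\ell)\langle\ell\rangle^{p+n-i}\sup_j\langle j\rangle^{i-d}\|\Delta^ir_\ell(j)\| .$$
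We write $R\in\Psi^d(\delta)$, and say that $R$ has order $d$, if this is at most $C\delta$. Only finitely many $(p,n)$, depending on $\nu$ and $\tau$, will be needed.

**Lemma 3.1 (Calculus).**

1. *Orders add under composition and are preserved by adjoints.*
2. *The symbol of $RR'$ equals $rr'$ up to a term of one order less. So a commutator of scalar symbols gains one order.*
3. *$|\cdot|_{0,p,n}$ is a Banach algebra norm, up to a constant.*
4. *An operator of order $d$ maps $Y_{p,r+d}$ into $Y_{p,r}$.*

*Each operation uses finitely many additional indices $(p,n)$. The constants do not depend on $s$. If one factor is measured in the Hilbert–Schmidt norm, so is the product.*

*Proof.* The product has coefficients $\sum_{\ell'}r_{\ell-\ell'}(j+k\cdot\ell')r'_{\ell'}(j)$, and the adjoint has coefficients $r_{-\ell}(j+k\cdot\ell)^*$. Apply the Leibniz rule for $\Delta$ and the inequality
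$$\langle j+k\cdot\ell'\rangle^d\le C\langle j\rangle^d\langle\ell'\rangle^{|d|}.$$
For item 2, write $r(j+k\cdot\ell')-r(j)$ as a sum of differences. For item 3, a total of $i$ differences on the left factor costs $\langle\ell'\rangle^i$, which the exponent in the norm absorbs. Item 4 is Young's inequality. ∎

## 4. Transversality and approximate solutions

### 4.1. Melnikov conditions

**Definition 4.1.** An *admissible spectrum* attaches to each $j\in\mathbb Z$ the following real numbers, called branches:

- *slow* branches $0$ and $\lambda_{j,n}$, $n\ge1$;
- *surface* branches $\lambda_j^\pm$, if $|j|\notin\{0,k_1,\dots,k_\nu\}$.

They must satisfy
$$|\lambda_{j,n}|\le C(n\langle j\rangle)^{-1/2},\qquad \big|\lambda_j^\pm\mp\operatorname{sgn}(j)|j|^{1/2}\big|\le C,$$
$$|\lambda_j^\pm-\lambda_{j'}^\pm|\le C\langle j-j'\rangle|j|^{-1/2}\quad\text{if }|j-j'|\le|j|/2 .$$
The *unperturbed* spectrum has $\lambda_{j,n}=0$ and $\lambda_j^\pm=\pm\operatorname{sgn}(j)\Omega_j$.

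For $\tilde\omega\in\mathbb R^\nu$ and $\ell\ne0$, the Melnikov condition is
$$
|\tilde\omega\cdot\ell-\lambda+\lambda'|\ge\upsilon|\ell|^{-\tau}\quad\text{for all branches }\lambda\text{ at }j,\ \lambda'\text{ at }j',\ \text{with } j-j'=k\cdot\ell. \tag{4.1}
$$
The case $\lambda=\lambda'=0$ is the Diophantine condition.

**Lemma 4.2 (Resonant sets).** *Given $C_0,c_0>0$ there is $\tau$ with the following property. Let a bounded vector $\tilde\omega$ and an admissible spectrum depend measurably on a parameter, and let $|\ell|$ be large. Suppose that for any two branches and any $\delta\in(0,1)$,*
$$\operatorname{meas}\{|\tilde\omega\cdot\ell-\lambda+\lambda'|<\delta\}\le|\ell|^{C_0}\delta^{c_0}.$$
*Then (4.1) with $\upsilon=1/2$ holds for this $\ell$ outside a set of measure $|\ell|^{-\nu-1}$.*

*Proof.* Call $\max(|j|,n)$ the index of a branch, with $n=1$ for the surface branches and for $0$. There are $O(R^2)$ branches of index at most $R$. Let $R_i=|\ell|^{2\tau_i+3}$ for $i=1,2$, and impose:

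- (a) $|\tilde\omega\cdot\ell|\ge|\ell|^{-\tau_1}$;
- (b) $|\tilde\omega\cdot\ell\pm\lambda|\ge|\ell|^{-\tau_2}$ for all branches of index at most $R_1$;
- (c) $|\tilde\omega\cdot\ell-\lambda+\lambda'|\ge|\ell|^{-\tau}$ for all pairs with indices at most $R_2$.

Choosing $\tau_1<\tau_2<\tau$ successively large, we exclude a set of measure at most $|\ell|^{-\nu-1}$.

Take a pair as in (4.1), and suppose first that $\max(|j|,|j'|)>R_1$. Then $j$ and $j'$ have the same sign and comparable size. If both branches are slow, or both are surface branches with the same superscript, then $|\lambda-\lambda'|\le C|\ell|R_1^{-1/2}$ and (a) suffices. Otherwise $|\lambda-\lambda'|\ge cR_1^{1/2}\gg|\ell|$.

Now let $|j|,|j'|\le R_1$. If both indices exceed $R_1$, both branches are $O(R_1^{-1/2})$ and (a) suffices. If one index is at most $R_1$ and the other exceeds $R_2$, the second branch is $O(R_2^{-1/2})$ and (b) suffices. In the remaining case (c) applies. ∎

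**Proposition 4.3 (Non-resonant depths).** *For almost every $h$, the vector $\omega^0$ and the unperturbed spectrum satisfy (4.1) for all $\ell\neq0$, with some constants $\upsilon_0,\tau_0$.*

*Proof.* As $h\to\infty$,
$$\Omega_n=\sqrt n\,\big(1-e^{-2nh}+O(e^{-4nh})\big).$$
Hence the analytic functions $1,\Omega_1,\Omega_2,\dots$ of $h$ are linearly independent. On a compact interval of depths, compactness gives $n_0$ and $c>0$ such that
$$\max_{1\le n\le n_0}|\partial_h^n\omega^0\cdot\ell|\ge c|\ell| .$$
Every $h$-derivative of $\Omega_j$ of positive order is bounded uniformly in $j$. So for large $|\ell|$ all the divisors obey this lower bound with $c/2$.

We use the sublevel estimate [Ru, Theorem 17.1]. If on an interval $\max_{1\le n\le n_0}|g^{(n)}|\ge c$ and $|g^{(n)}|\le C$ for $1\le n\le n_0+1$, then $\operatorname{meas}\{|g|<\delta\}\le C'\delta^{1/n_0}$. Apply it to the divisors divided by $|\ell|$. By Lemma 4.2 and the Borel–Cantelli lemma, for almost every $h$ condition (4.1) holds for all but finitely many $\ell$.

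Finally fix $\ell\ne0$. No branch involves $\Omega_{k_i}$, so no divisor vanishes identically. Outside a countable set of depths they are all non-zero. As $|j|\to\infty$ they tend to $\omega^0\cdot\ell$ or to infinity, so their moduli have a positive infimum. ∎

For such a depth we fix an integer $\tau\ge\tau_0$ given by Lemma 4.2 with $C_0=2\tau_0+3$ and $c_0=1$. We also fix $\upsilon=\frac14\min(\upsilon_0,\Omega_1,1)$.

### 4.2. Approximate solutions and twist

**Lemma 4.4 (Approximate solutions).** *Let $h$ be as in Proposition 4.3 and let $N\ge4$. There are $S^{\rm app}=\varepsilon S_1+\dots$ and $\omega^{\rm app}$, polynomial in $\varepsilon$ and smooth in $\xi\in\Xi$, with*
$$F(S^{\rm app},\omega^{\rm app})=O(\varepsilon^{N+1}).$$
*The first-order displacement is (1.2), and (1.3) holds. Moreover $m=1+O(\varepsilon^2)$, and for a matrix $T=T(h)$,*
$$
\tilde\omega:=\omega/m=\omega^0+\varepsilon^2T\xi+O(\varepsilon^3). \tag{4.2}
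$$

*Proof.* Take
$$S_1=\sum_i\frac{\sqrt{\xi_i}\,\sinh k_i(b+h)}{k_i\sinh k_ih}\,\sin\theta_i .$$
At each higher order we must solve, for finitely many $\ell\ne0$ and with $j=k\cdot\ell$,
$$-i(\omega^0\cdot\ell)(f''-j^2f)=r_1,\qquad (\omega^0\cdot\ell)^2f'(0)-j^2f(0)=r_2,\qquad f(-h)=0 .$$
This is uniquely solvable when $(\omega^0\cdot\ell)^2\notin\{0,\Omega_j^2\}$. By Proposition 4.3, that is the case unless $\ell=\pm e_i$.

For $\ell=e_i$ there is one real solvability condition. At order $\varepsilon^{n+1}$, the $\varepsilon^n$-coefficient of $\omega_i$ enters it multiplied by a non-zero multiple of $\sqrt{\xi_i}$. So the condition determines this coefficient.

Quadratic terms contain no harmonic $e_i$. In the cubic terms, its coefficient is $\sqrt{\xi_i}$ times a linear function of $\xi$. Terms of $\sqrt A$ and $\Gamma$ that are linear in $S$ have zero average. This gives (4.2) and $m=1+O(\varepsilon^2)$. Inserting (1.2) into the quadratic part of $\Gamma$ gives (1.3). ∎

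**Lemma 4.5 (Twist).** *$\det T(h)\neq0$ outside a discrete set of depths.*

*Proof.* The entries of $T$ are meromorphic on $(0,\infty)$, so it suffices to consider $h\to0$. Divide $b,Y,S$ by $h$ and $\omega$ by $\sqrt h$. This multiplies $T$ by a non-zero scalar. Up to constant factors,
$$\Gamma=X_{ta}X_b-X_{tb}X_a+h^2(Y_{ta}Y_b-Y_{tb}Y_a),\qquad \mathsf e=X_{tt}\,dX+(1+h^2Y_{tt})\,dY .$$
Also $\omega_i^0=k_i-h^2k_i^3/6+O(h^4)$ and $S_1=(1+b)s_1+O(h^2)$, where
$$\eta_1:=\partial_as_1=\sum_i\sqrt{\xi_i}\cos\theta_i .$$

For $h=0$, $\omega=k$ and $S=(1+b)s(\theta)$, one finds
$$\Gamma=0,\qquad F_2=\partial_a\big(\tfrac12(1+\eta)^{-2}+\eta\big),\qquad \eta=(\partial_as)\circ\vartheta .$$
The quadratic part of this $F_2$ is $\frac32\partial_a(s_a^2)$.

On a mode with $j\neq0$, the linear problem has a bounded inverse as $h\to0$, except on the homogeneous solution $1+b+O(h^2)$. On that solution the boundary operator is multiplication by $j^2\delta(\ell)$, where
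$$\delta(\ell)=\frac{(\omega^0\cdot\ell)^2}{j^2}\,hj\coth hj-1=\frac{h^2}{3j}\Big(j^3-\sum_i\ell_ik_i^3\Big)+O(h^4).$$
Thus $\delta(2e_i)\sim h^2k_i^2$ and $\delta(e_i\pm e_n)\sim\pm h^2k_ik_n$.

It follows that $S_2=(1+b)s_2+O(1)$, where $\eta_2=\partial_as_2$ solves $\delta(\ell)\hat\eta_2=\frac32\widehat{\eta_1^2}$ to leading order:
$$\eta_2=\frac3{2h^2}\Big(\sum_i\frac{\xi_i}{2k_i^2}\cos2\theta_i+\sum_{i<n}\frac{\sqrt{\xi_i\xi_n}}{k_ik_n}\big(\cos(\theta_i+\theta_n)-\cos(\theta_i-\theta_n)\big)\Big).$$

Let $\omega_{2,i}$ be the $\varepsilon^2$-coefficient of $\omega_i$. At third order, $2\omega_{2,i}\sqrt{\xi_i}/k_i$ equals the coefficient of $\cos\theta_i$ in $3\eta_1\eta_2$, up to $O(1)$. The terms with $n\ne i$ cancel, so
$$\omega_{2,i}=\frac{9\xi_i}{16h^2k_i}+O(1).$$
The $\varepsilon^2$-coefficient of $m$ involves only $S_1$, so it is $O(1)$. Hence $h^2T\to\operatorname{diag}(9/(16k_i))$. ∎

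From now on $h$ is a fixed depth for which Proposition 4.3 holds and $\det T\ne0$.

## 5. Nash–Moser iteration and measure estimates

The unknown is $U=(U_1,U_2)$, where $U_1(\theta,b)$ is real and odd and $U_2\in\mathbb R^\nu$. We put
$$S=S^{\rm app}+\varepsilon^4\int_{-h}^bU_1\,db,\qquad \omega=\omega^{\rm app}+\varepsilon^4U_2,\qquad \mathcal F(U)=F(S,\omega).$$
For $\|U\|_\sigma\le2$, formulas (1.3) and (4.2) remain true, $m=1+O(\varepsilon^2)$ and $\mathcal F(U)=O(\varepsilon^4)$. For $\|\hat U\|_\sigma\le1$ we have
$$
\|d\mathcal F(U)\hat U\|_0\le C\|\hat U\|_\sigma,\qquad \|\mathcal F(U+\hat U)-\mathcal F(U)-d\mathcal F(U)\hat U\|_0\le C\|\hat U\|_\sigma^2. \tag{5.1}
$$
Sections 6–9 prove the following.

**Theorem 5.1 (Approximate inverse).** *There is $\sigma$, independent of $N$, such that the following holds for small $\varepsilon$. Let $\xi\in\Xi$ be $1$-Lipschitz on $\mathcal P$, and let $\|U\|_\sigma\le2$. Assume that $|\tilde\omega\cdot\ell|\ge\upsilon|\ell|^{-\tau}$ on $\mathcal P$ for all $\ell\neq0$.*

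1. *There is an admissible spectrum, determined pointwise by $(\xi,U)$. Each branch differs from the unperturbed one by at most $C\varepsilon^2$ in Lipschitz norm.*

2. *Suppose that this spectrum satisfies (4.1) on $\mathcal P$ for all $\ell\neq0$. Then there is a linear map $\mathbf T$, acting on real $r=(r_1,r_2)$ with $r_1$ even of zero average and $r_2$ odd, such that*
$$
\begin{aligned}
\|\mathbf Tr\|_s&\le C_s\varepsilon^{-\sigma}\big(\|r\|_{s+\sigma}+\|U\|_{s+\sigma}\|r\|_\sigma\big)\quad\text{for all }s,\\
\|d\mathcal F(U)\mathbf Tr-r\|_0&\le C\varepsilon^{-\sigma}\|\mathcal F(U)\|_\sigma\|r\|_\sigma .
\end{aligned} \tag{5.2}
$$

*The constants and the threshold for $\varepsilon$ do not depend on $\mathcal P$ or $U$.*

### 5.1. The iteration

Fix
$$N=4\sigma+5,\qquad K_n=\varepsilon^{-(3/2)^n},\qquad \upsilon_n=\upsilon(1+2^{-n}).$$
Start from $U^0=0$ on $\mathcal C_0=\Xi$. Given $U^n$ on $\mathcal C_n$, first impose the Diophantine condition on $\tilde\omega(U^n)$. Then impose (4.1) on the spectrum of $U^n$. Both conditions use the constants $\upsilon_n,\tau$. Call the resulting compact set $\mathcal C_{n+1}$, and on it put
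$$U^{n+1}=U^n-\Pi_{K_n}\mathbf T_n\mathcal F(U^n).$$

**Proposition 5.2 (Nash–Moser).** *For small $\varepsilon$ and all $n$ and $s$,*
$$\|U^n\|_{2\sigma}\le1,\qquad \|\mathcal F(U^n)\|_0\le K_n^{-N},\qquad \|U^{n+1}-U^n\|_s\le C_sK_n^{-4}.$$

*Proof.* The first two bounds hold for $n=0$. Assume them up to $n$. For $s\ge2\sigma$, (5.2) and smoothing give
$$1+\|U^{n+1}\|_s\le C_sK_n^{3\sigma}(1+\|U^n\|_s).$$
Iterating this bound gives
$$1+\|U^n\|_s\le C_s^nK_n^{6\sigma}\le C_s'K_n^{7\sigma}.$$
Hence $\|\mathbf T_n\mathcal F(U^n)\|_s\le C_sK_n^{8\sigma}$ for every $s$.

Interpolation with a fixed high norm gives $\|\mathcal F(U^n)\|_{2\sigma}\le CK_n^{1-N}$. By (5.2), $\|\mathbf T_n\mathcal F(U^n)\|_\sigma\le CK_n^{\sigma+1-N}$. Interpolating again,
$$\|U^{n+1}-U^n\|_s\le C_sK_n^{\sigma+2-N}\le C_sK_n^{-4}.$$
Summing these bounds gives $\|U^{n+1}\|_{2\sigma}\le1$.

Finally, (5.1) and (5.2) give
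$$\|\mathcal F(U^{n+1})\|_0\le C\|(1-\Pi_{K_n})\mathbf T_n\mathcal F(U^n)\|_\sigma+CK_n^{2\sigma+2-2N}.$$
By the high norm bound, the first term is at most $CK_n^{-2N}$. Since $N>4\sigma+4$, the sum is at most $K_{n+1}^{-N}$. ∎

On $\mathcal C_\varepsilon=\bigcap_n\mathcal C_n$ the sequence converges in $C^\infty$ to a zero of $\mathcal F$, with bounds uniform in $\varepsilon$. By Lemmas 2.1 and 4.4, this gives the solutions of Theorem 1.1.

### 5.2. Measure estimates

Consider the conditions imposed at step $n$. Each divisor equals its unperturbed value, plus $\varepsilon^2T\xi\cdot\ell$, plus a function of Lipschitz norm at most $C(\varepsilon^3|\ell|+\varepsilon^2)$.

If $|\ell|^{\tau_0+1}\le\varepsilon^{-1}$, the total change is at most $C\varepsilon|\ell|^{-\tau_0}$. By Proposition 4.3 nothing is excluded.

For larger $|\ell|$, each divisor is monotone in the direction $T^T\ell$, with difference quotients at least $c\varepsilon^2|\ell|$. Its $\delta$-sublevel set therefore has measure at most $|\ell|^{2\tau_0+3}\delta$. By Lemma 4.2, this $\ell$ excludes a set of measure at most $C|\ell|^{-\nu-1}$. In particular
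$$|\mathcal C_0\setminus\mathcal C_1|\le C\varepsilon^{1/(\tau_0+1)}.$$

Let $n\ge1$ and $\xi\in\mathcal C_n$. Passing from $U^{n-1}(\xi)$ to $U^n(\xi)$ changes $\tilde\omega$ by $O(K_{n-1}^{-4})$. If the new $\tilde\omega$ is Diophantine, the same bound holds for all branches. To see this, apply Theorem 5.1(1) to the two-point space $\{U^{n-1}(\xi),U^n(\xi)\}$ with the distance $\|\cdot\|_\sigma$.

Since $\upsilon_{n-1}-\upsilon_n=\upsilon2^{-n}$, the conditions with $|\ell|^{\tau+1}\le K_{n-1}$ are inherited from the previous step. Hence
$$|\mathcal C_n\setminus\mathcal C_{n+1}|\le CK_{n-1}^{-1/(\tau+1)}.$$
Summing over $n$ gives $|\Xi\setminus\mathcal C_\varepsilon|\le C\varepsilon^{1/(\tau+1)}$. This proves Theorem 1.1, given Theorem 5.1.

## 6. Hamiltonian structure of the linearized operator

From here on we work under the hypotheses of Theorem 5.1.

### 6.1. The Green operator

Let $u=\mathcal G(q,n)$ solve
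$$\operatorname{div}(G\nabla u)=q,\qquad \partial_nu=n,\qquad u|_{b=-h}=0 .$$
Let $\mathcal A=D^2-\partial_b^2$, with a Dirichlet condition at $b=-h$ and a Neumann condition at $b=0$. Put $\mathcal Q=\nabla\mathcal A^{-1/2}$ and $\mathfrak tf=(\mathcal A^{-1/2}f)|_{b=0}$. The weak formulation reads
$$
\mathcal G(q,n)=\mathcal A^{-1/2}\big(1+\mathcal Q^*(G-1)\mathcal Q\big)^{-1}\big(\mathfrak t^*n-\mathcal A^{-1/2}q\big). \tag{6.1}
$$

At wave number $j$, the eigenvalues of $\mathcal A$ are $j^2+\pi^2(n+\frac12)^2/h^2$, $n\ge0$. The eigenfunction expansion shows that, as symbols acting on $L^2(I)$:

- $\mathcal Q$ has order $0$;
- $\mathfrak t$ has order $-\frac12$;
- $\mathcal A^{-1/2}$ has order $-1$ in operator norm and order $-\frac12$ in Hilbert–Schmidt norm.

The inverse in (6.1) lies in $1+\Psi^0(\varepsilon)$, by a Neumann series. So $\mathcal G$ is $\theta$-tame with values in $H^1(I)$.

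The equation expresses $u_{bb}$ through $q$ and derivatives of $u$ of anisotropic order at most $2\mu-1$. Hence $\mathcal G$ is $\theta$-tame with values in $H^2(I)$, and by induction on $s$ it is tame.

**Lemma 6.1 (Neumann–Dirichlet operator).** *Let $\mathcal Kn=\mathcal G(0,n)|_{b=0}$. On functions of zero $a$-average,*
$$\mathcal K-|D|^{-1}\tanh h|D|\in\Psi^{-2}(\varepsilon).$$

*Proof.* Let $\chi(b)$ equal $1$ near $0$ and vanish near $-h$. Let $\mathcal B$ be the operator with $L^2(I)$-valued symbol $\chi(b)e^{\lambda b}$, where
$$\lambda=\frac{|j|-iG^{ab}j}{G^{bb}}\Big|_{b=0}.$$
Then $\mathcal B|_{b=0}=1$ and $\partial_n\mathcal B=|D|$. Since $\det G=1$, at $b=0$ we have
$$G^{bb}\lambda^2+2iG^{ab}j\lambda-G^{aa}j^2=0 .$$
The symbol $b^n\chi e^{\lambda b}$ has order $-n-\frac12$. The leading terms therefore cancel, and $\operatorname{div}(G\nabla\mathcal B)$ has order $\frac12$. Taking traces,
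$$1=\mathcal K|D|+\mathcal G\big(\operatorname{div}(G\nabla\mathcal B),0\big)\big|_{b=0}.$$
By (6.1) the last term has order $-1$. Subtract the same identity for $G=1$. ∎

### 6.2. A first order system

For $Z=(\eta(\theta),\kappa(\theta),q(\theta,b))$ of zero $a$-average, let $u=\mathcal G(q,\kappa-\frac{\gamma_0}2\eta)$ and
$$
LZ=\Big(\partial_t\eta-\partial_au|_{b=0},\ \ \partial_t\kappa-\partial_a\big(A\eta-\tfrac{\gamma_0}2u|_{b=0}\big),\ \ \partial_tq+\gamma'\partial_au\Big). \tag{6.2}
$$
The operator $L$ is real and exchanges even and odd functions. The system $LZ=0$ is Hamiltonian, with energy and Poisson operator
$$\tfrac12\int A\eta^2\,da+\tfrac12\iint G\nabla u\cdot\nabla u\,da\,db,\qquad \begin{pmatrix}0&\partial_a\\ \partial_a&0\end{pmatrix}\oplus\gamma'\partial_a .$$

By (1.3), $\rho=\sqrt{\gamma'}$ satisfies $\rho=O(\varepsilon)$ and $\rho^{-1}=O(\varepsilon^{-1})$. We identify $Z$ with $z=(z_+,z_-,z_0)$ through
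$$\eta=\frac{\Omega_D^{1/2}(z_++z_-)}{\sqrt2},\qquad \kappa=\frac{|D|\Omega_D^{-1/2}(z_--z_+)}{\sqrt2},\qquad q=\rho|D|^{1/2}z_0 .$$
We call $z_\pm$ the surface components and $z_0$ the bulk component. In these variables
$$L=\partial_t+JH,\qquad J=i\operatorname{sgn}(D)\operatorname{diag}(1,-1,-1),\qquad H=H^* .$$
An operator $R$ is *Hamiltonian* if $JR$ is symmetric, that is, if $R=JR^*J$.

From now on, perturbations are measured with the Hilbert–Schmidt norm on $\mathbb C^2\oplus L^2(I)$. By (6.1) and Lemma 6.1,
$$
H=\operatorname{diag}(\Omega_D,\Omega_D,0)+\frac{A-1}2\,|D|^{1/2}\begin{pmatrix}1&1&0\\1&1&0\\0&0&0\end{pmatrix}+H',\qquad H'\in\Psi^0(\varepsilon), \tag{6.3}
$$
and the bulk–bulk entry of $H'$ lies in $\Psi^{-1/2}(\varepsilon^2)$.

We need one more piece of information about the first order in $\varepsilon$. Say that an operator has *property* (P), in a given norm, if it equals $\varepsilon R^{(1)}+O(\varepsilon^2)$ with $R^{(1)}$ bounded, and:

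- the surface–surface entries of $R^{(1)}$ contain only the harmonics $\ell=\pm e_i$;
- its surface–bulk and bulk–surface entries contain only $\ell=0$;
- its bulk–bulk entry is zero.

The perturbation in (6.3) has property (P). Indeed, $G-1$ and $A-1$ contain only the harmonics $\pm e_i$ at first order, $\gamma_0=O(\varepsilon^2)$, and each bulk index brings a factor $\rho(b)$.

### 6.3. Isotropic solutions

Let $v^\dagger z$ denote the $a$-average of the pairing $v^*Jz$ in $\mathbb C^2\oplus L^2(I)$. For rows of vectors this is a matrix. We have
$$(v^\dagger z)^*=-z^\dagger v,\qquad \partial_t(v^\dagger z)=(Lv)^\dagger z+v^\dagger Lz. \tag{6.4}$$
If $v$ and $z$ have the same parity, then $v^\dagger z$ is odd.

Write $Q=O_F$ if
$$\|Q\|_s\le C_s\varepsilon^{-1}(\|F\|_{s+\sigma}+\|U\|_{s+\sigma}\|F\|_\sigma)\quad\text{for all }s.$$
This implies $Q=O(\varepsilon^3)$.

Let $f_i=\hat f_i/(\varepsilon\sqrt{\xi_i})$, which is even. Apply (2.2) with $\delta S=\partial_iS$ and $\delta\omega=0$. The left sides are $\partial_iF_1$ and $\partial_iF_2$. Hence the odd triple
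$$
Z_i=\big(\partial_af_i|_{b=0},\ \ \partial_n\partial_tf_i+\tfrac{\gamma_0}2\partial_af_i|_{b=0},\ \ -\gamma'\partial_af_i\big) \tag{6.5}
$$
annihilates (6.2) up to $O_F$, with $u=\partial_tf_i+O_F$.

The $a$-average of the second component of $Z_i$ is odd and has time derivative $O_F$. So it is $O_F$. We remove it and call the result $v_i$. The row $v=(v_1,\dots,v_\nu)$ satisfies
$$Lv=O_F,\qquad v=v^0+O(\varepsilon),\qquad v_i^0=(-\sqrt2\,\Omega_{k_i}^{-1/2}\sin\theta_i,0,0).$$

Let $w_i^0$ be the multiple of $(\cos\theta_i,0,0)$ for which $v^{0\dagger}w^0=1$. Put
$$w=w^0(v^\dagger w^0)^{-1},\qquad c=v^\dagger v,\qquad \tilde v=v-\tfrac12wc .$$
The matrix $c$ is odd, so (6.4) gives $c=O_F$. One checks directly that
$$\tilde v^\dagger\tilde v=0,\qquad \tilde v^\dagger w=1,\qquad w^\dagger w=0 .$$
By (6.4), $(L\tilde v)^\dagger\tilde v$ is Hermitian. Hence
$$
\mathcal E=-(L\tilde v)w^\dagger-w(L\tilde v)^\dagger-w\big((L\tilde v)^\dagger\tilde v\big)w^\dagger \tag{6.6}
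$$
is Hamiltonian, and $\mathcal E\tilde v=L\tilde v$. It has size $O(\varepsilon^3)$ and any fixed negative order.

The operator $\tilde L=L-\mathcal E$ is real and exchanges parities. It has the structure (6.3) with property (P), and $\tilde L\tilde v=0$.

## 7. Reduction up to a compact remainder

For $p\ge0$ define
$$|||R|||_p=\sum_\ell\langle\ell\rangle^p\sup_j\langle j\rangle^{1/2}W_j(\ell)\|r_\ell(j)\|_{HS},\qquad W_j(\ell)=\sup_{k\cdot\ell'=j}\frac{W(\ell+\ell')}{W(\ell')}.$$
We have $1\le W_j\le W$ and $W_j(\ell+\ell')\le W_{j+k\cdot\ell'}(\ell)W_j(\ell')$. Hence $|||\cdot|||_0$ is submultiplicative and bounds the operator norm on $Y_{0,0}$. Moreover
$$|||RR'|||_p\le C_p\big(|||R|||_p|||R'|||_0+|||R|||_0|||R'|||_p\big).$$
Fix $\beta=2\tau+2$ and $M=\beta+\nu+4$.

**Proposition 7.1 (Regularization).** *There is a symplectic map $\Phi$ such that*
$$L_1:=\Phi^{-1}\tilde L\Phi=\partial_t+J\operatorname{diag}\big(m\Omega_D+d^+(D),\ m\Omega_D+d^-(D),\ 0\big)+R_1 .$$
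*The $d^\pm$ are real multipliers in $\Psi^0(\varepsilon^2)$. The operator $R_1$ is Hamiltonian and has property (P) for the norm $|||\cdot|||_\beta$. For the finitely many $p$ needed below, the maps $\Phi^{\pm1}-1:Y_{p,1}\to Y_{p,0}$ and $R_1:Y_{p,0}\to Y_{p,0}$ have norm $O(\varepsilon)$.*

*Proof.* **Step 1: symmetrization.** Let $X_0=-\frac14\log A\,\begin{pmatrix}0&1\\1&0\end{pmatrix}$ act on the surface components. Let $X=\frac12(X_0+JX_0^*J)$, compressed to functions of zero $a$-average. Then $X$ is Hamiltonian and equals $X_0$ up to order $-1$.

The leading matrix in (6.3) has eigenvalue $A$ on $(1,1)$ and eigenvalue $1$ on $(1,-1)$. Conjugation by $e^X$ replaces $H$ by $e^{X^*}He^X$ plus a term of order zero. Both eigenvalues become $\sqrt A$. So the leading symbol of $JH$ becomes
$$\operatorname{diag}(p_+,p_-,p_0)=i\operatorname{sgn}(j)\sqrt A\,|j|^{1/2}\operatorname{diag}(1,-1,0).$$

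**Step 2: decoupling.** Write the operator as $\partial_t+P+R$, with $P$ diagonal and $R$ off-diagonal of order $d\le0$. Let $X$ be the Hamiltonian part of the operator with symbol
$$x_{\alpha\alpha'}=-\frac{r_{\alpha\alpha'}}{p_\alpha-p_{\alpha'}},\qquad \alpha\ne\alpha' .$$
The map $X\mapsto JX^*J$ preserves commutators and fixes $P$ and $R$. So by Lemma 3.1, the operators $X$, $\partial_tX$ and $R+[P,X]$ have order $d-\frac12$.

Conjugation by $e^X$ therefore lowers the off-diagonal order to $d-\frac12$. It changes the diagonal by terms of order at most $-\frac12$. After $2M$ steps the off-diagonal part lies in $\Psi^{-M}(\varepsilon)$, and the bulk–bulk entry still has order $-\frac12$.

**Step 3: averaging the surface entries.** Now let $P$ consist of the two diagonal surface entries. For a diagonal operator $B$ of order $\frac12$ on the surface components, put
$$Q(B)=\sum_{n=1}^{2M}(-\operatorname{ad}B)^n\Big(\frac P{n!}+\frac{\partial_tB}{(n+1)!}\Big).$$
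This has order $0$. If $B-B'$ has order $d$, then $Q(B)-Q(B')$ has order $d-\frac12$.

Set $B_0=0$ and $B_{n+1}=-\partial_t^{-1}(P+Q(B_n))$. Then $B_{n+1}-B_n$ has order $(1-n)/2$. The Hamiltonian operator $B=B_{2M+1}\in\Psi^{1/2}(\varepsilon)$ satisfies
$$P+\partial_tB+Q(B)=\langle P+Q(B_{2M})\rangle+\Psi^{-M}(\varepsilon).$$
The average is a Hamiltonian multiplier. It has the form $\pm i\operatorname{sgn}(j)(m\Omega_j+d_j^\pm)$, with $d^\pm$ real of order $0$.

We conjugate by $e^B$. By Taylor's formula, $R_1$ is a sum of symbols of order $-\frac12$ and of terms $e^{-tB}R'e^{tB}$ with $R'\in\Psi^{-M}(\varepsilon)$, possibly integrated over $t\in[0,1]$.

**Step 4: estimates.** Let $\varpi$ be the weight of $Y_{p,r}$. Since $\Lambda\ge s^2$,
$$\Big|\frac{\varpi(\ell+\ell')}{\varpi(\ell')}-1\Big|\le CW(\ell)\langle\ell\rangle^{p+|r|+1}\langle k\cdot\ell'\rangle^{-1/2}.$$
Hence $\varpi B\varpi^{-1}-B$ is bounded on $\ell^2$. So is $B+B^*=B-\operatorname{sgn}(D)B\operatorname{sgn}(D)$. The energy estimate, applied first to truncations in $|D|$, shows that $e^{tB}$ exists and is bounded on $Y_{p,r}$, uniformly in the parameter.

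By Duhamel's formula, each of the following operations on $e^{tB}$ costs half a power of $\langle D\rangle$ and gains a factor $\varepsilon$: commuting with $\partial_\theta$, taking a difference quotient in the parameter, and subtracting $1$. This gives the bounds on $\Phi^{\pm1}-1$, and on $R_1$ acting in $Y_{p,0}$.

By the choice of $M$, it also shows that
$$(e^{-tB}R'e^{tB}-R')\langle D\rangle^{1/2}$$
is $O(\varepsilon^2)$ on $Y_{0,0}$, together with up to $\beta+\nu+1$ commutators with $\partial_\theta$. Translations in $\theta$ are isometries of $Y_{0,0}$. So the harmonic $\ell$ of this operator has norm at most $C\varepsilon^2\langle\ell\rangle^{-\beta-\nu-1}$.

The norm of a single harmonic on $Y_{0,0}$ is $\sup_jW_j(\ell)\|r_\ell(j)\|$. The bulk–bulk entry of the difference vanishes, so its coefficients have bounded rank. Therefore
$$|||e^{-tB}R'e^{tB}-R'|||_\beta\le C\varepsilon^2.$$

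It remains to check (P). At first order in $\varepsilon$, each step acts on the entries of the perturbation by Fourier multipliers, $\partial_t^{\pm1}$ and adjoints. Step 1 also adds surface entries that are linear in $A-1$. All these operations preserve (P). In particular the first-order surface entries have zero average, so $d^\pm\in\Psi^0(\varepsilon^2)$. ∎

## 8. Block-diagonalization and invertibility

### 8.1. The normal operator

In this section we rename
$$v=\Phi^{-1}\tilde v,\qquad w=w^0(v^\dagger w^0)^{-1}.$$
Then $L_1v=0$, $v^\dagger v=w^\dagger w=0$ and $v^\dagger w=1$. Both $v-v^0$ and $L_1w$ are $O(\varepsilon)$ in $Y_{p,0}$.

Let $\Pi_\perp$ remove the wave numbers $\pm k_i$ from $z_+$. Every $z$ decomposes uniquely as
$$z=v\phi+wy+\Sigma\zeta,\qquad \Sigma\zeta=\zeta-wv^\dagger\zeta,\qquad \zeta=\Pi_\perp\zeta .$$
The coordinates are
$$\phi=-w^\dagger z,\qquad y=v^\dagger z,\qquad \zeta=\Sigma^-z:=\Pi_\perp(z+vw^\dagger z).$$
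Using (6.4) we find
$$L_\perp:=\Sigma^-L_1\Sigma=\Pi_\perp\big[L_1-v(L_1w)^\dagger-(L_1w)v^\dagger-v(w^\dagger L_1w)v^\dagger\big]\Pi_\perp .$$
The sum of the last three terms is Hamiltonian. Since $\Pi_\perp v$ and $L_1w$ are $O(\varepsilon)$, its contribution is $O(\varepsilon^2)$ in $|||\cdot|||_\beta$.

We next deal with the reflected waves. Multiply the component of $z_-$ with wave number $\pm k_i$ by $e^{\pm i\theta_i}$. It then has wave number $\pm2k_i$ and frequency
$$\pm\big(\omega_i-m\Omega_{k_i}-d^-(\pm k_i)\big)=O(\varepsilon^2).$$
We put this frequency into the remainder. On this component $J=\mp i$, exactly as on $z_0$ at wave number $\pm2k_i$. The change involves only finitely many shifts of indices, so the norms $|||\cdot|||_p$ are replaced by equivalent ones.

Over each $j\neq0$ there are now at most three *parts*:

- two surface lines, if $|j|\notin\{k_1,\dots,k_\nu\}$;
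- a slow part, equal to $L^2(I)\oplus\mathbb C$ if $|j|=2k_i$ for some $i$, and to $L^2(I)$ otherwise.

On each part $J$ is a scalar. Let $[R]$ retain the harmonic $\ell=0$ of $R$, and only the entries from a part to itself. If $R$ is Hamiltonian, then $-i[R]$ is self-adjoint.

We have obtained
$$m^{-1}L_\perp=-\tilde\omega\cdot\partial_\theta+i\mathcal N_0+R^0 .$$
Here $\mathcal N_0=\pm\operatorname{sgn}(j)(\Omega_j+d^\pm_j/m)$ on the surface lines, and $\mathcal N_0=0$ on the slow parts. The unbounded part of $\mathcal N_0$ does not depend on the parameter. Moreover
$$
|||R^0|||_\beta\le C\varepsilon,\qquad |||[R^0]|||_0\le C\varepsilon^2. \tag{8.1}
$$
The second bound follows from (P). Indeed, before the shift, the entries that make up $[R^0]$ are surface–surface with $\ell=0$, bulk–bulk, or mixed with $\ell=\pm e_i$.

### 8.2. The KAM iteration

**Proposition 8.1 (Block-diagonalization).** *There is a self-adjoint multiplier $\mathcal N_\infty$, preserving each part, with*
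$$|||\mathcal N_\infty-\mathcal N_0|||_0\le C\varepsilon^2.$$
*Its eigenvalues give the spectrum of Theorem 5.1(1). If they satisfy (4.1) for all $\ell\ne0$, then $L_\perp$ has a $\theta$-tame inverse.*

*Proof.* Suppose that $\mathcal N_n$ and $R^n$ have been defined. On Hilbert–Schmidt maps from the fiber over $j$ to the fiber over $j+k\cdot\ell$, consider the self-adjoint operator
$$\mathcal D_nx=-(\tilde\omega\cdot\ell)x+\mathcal N_n(j+k\cdot\ell)\,x-x\,\mathcal N_n(j).$$
Let $\chi$ be smooth and even, equal to $0$ near $0$ and to $1$ outside $(-1,1)$. Put
$$\delta_n=\tfrac12\upsilon2^{-n\tau},\qquad g_n(x)=\chi(x/\delta_n)/x .$$
Let $R^n_{\le}$ and $R^n_{>}$ collect the harmonics with $|\ell|\le2^n$ and $|\ell|>2^n$ respectively. Define
$$E_n=R^n_\le-[R^n],\qquad X_n=i\,g_n(\mathcal D_n)E_n,\qquad \mathcal N_{n+1}=\mathcal N_n-i[R^n],$$
$$R^{n+1}=R^n_>+\int_0^1e^{-tX_n}\big[R^n-(1-t)E_n,\,X_n\big]e^{tX_n}\,dt .$$
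These definitions require no Melnikov condition. Since $g_n$ is real and odd, $X_n$ and $R^{n+1}$ are Hamiltonian.

The Fourier transform of $g_n'$ has $L^1$ norm $C\delta_n^{-2}$. By Duhamel's formula,
$$\|g_n(\mathcal D)-g_n(\mathcal D')\|\le C\delta_n^{-2}\|\mathcal D-\mathcal D'\| .$$
The Lipschitz constant of $\mathcal D_n$ is at most $C\langle\ell\rangle$. Hence
$$|||X_n|||_p\le C2^{n(\beta-1)}|||R^n|||_p,\qquad p=0,\beta .$$

With $a_n=|||R^n|||_0$ and $b_n=|||R^n|||_\beta$, we obtain
$$a_{n+1}\le2^{-n\beta}b_n+C2^{n(\beta-1)}a_n^2,\qquad b_{n+1}\le b_n\big(1+C2^{n(\beta-1)}a_n\big).$$
For small $\varepsilon$, induction gives $b_n\le2b_0$ and $a_n\le2^{\beta+2}b_0\,2^{-n\beta}$.

Since $[R^n_>]=0$, only the quadratic term contributes to $[R^{n+1}]$. So $|||[R^{n+1}]|||_0\le C\varepsilon^22^{-n\beta}$. Together with (8.1), this gives the limit $\mathcal N_\infty$ and its bound.

On each slow part, list alternately the positive eigenvalues in decreasing order and the negative ones in increasing order, padding with zeros. By the min–max principle, each branch differs from the unperturbed one by at most $C\varepsilon^2$ in Lipschitz norm. The spectrum is admissible, because $d^\pm\in\Psi^0$ and
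$$\|\mathcal N_\infty(j)-\mathcal N_0(j)\|_{HS}\le C\varepsilon^2\langle j\rangle^{-1/2}.$$
The whole construction is pointwise in $(\xi,U)$ and does not depend on $s$.

Now assume (4.1). We have $\|\mathcal N_n-\mathcal N_\infty\|\ll\delta_n$. So $|\mathcal D_n|\ge\delta_n$ for $0<|\ell|\le2^n$. For $\ell=0$ and two distinct parts, the spectral gap is at least $\Omega_1/2\ge\delta_n$. The cutoff is therefore inactive, and
$$[-\tilde\omega\cdot\partial_\theta+i\mathcal N_n,\,X_n]=-E_n .$$
It follows that $e^{X_n}$ conjugates the $n$-th operator to the next one.

The products $e^{X_0}\cdots e^{X_n}$ and their inverses converge on $Y_{0,0}$ for every $s$, so the limits are $\theta$-tame. They conjugate $m^{-1}L_\perp$ to $-\tilde\omega\cdot\partial_\theta+i\mathcal N_\infty$. By (4.1) with $j'=0$, this operator is invertible with a loss of $2\tau+1$ derivatives. ∎

**Proposition 8.2 (Invertibility).** *Assume (4.1) for all $\ell\ne0$. For every real odd $g$ of zero $a$-average, there are a real even $z$ and $\alpha\in\mathbb R^\nu$ such that*
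$$\tilde Lz=g+\tilde v\alpha .$$
*The map $g\mapsto(z,\alpha)$ is linear and $\theta$-tame.*

*Proof.* Let $g_1=\Phi^{-1}g$ and $\Phi^{-1}z=v\phi+wy+\Sigma\zeta$. By (6.4) and $L_1v=0$, the equation becomes
$$
\begin{aligned}
\partial_ty&=v^\dagger g_1,\\
L_\perp\zeta&=\Sigma^-\big(g_1-(L_1w)y\big),\\
\partial_t\phi&=\alpha-w^\dagger g_1-(L_1w)^\dagger(wy+\Sigma\zeta).
\end{aligned}
$$
The function $v^\dagger g_1=\tilde v^\dagger g$ is odd, so the first equation is solvable. Proposition 8.1 solves the second. We choose $\alpha$ so that the right side of the third has zero average, and solve it.

Finally, replace $z$ by the even part of its real part, and $\alpha$ by its real part. The equation still holds, because $\tilde L$ is real and exchanges parities, and $\tilde v$ is real and odd. ∎

## 9. Proof of Theorem 5.1

Item 1 is contained in Proposition 8.1. We construct the map $\mathbf T$ of item 2.

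**The forced system.** Given $r$, and given $\psi\in H^2(I)$ with $\psi(-h)=0$, put
$$u_*=\mathcal G\big(r_1+\psi'',\ \psi'(0)-\partial_t^{-1}r_2\big),\qquad g=\big(\partial_au_*|_{b=0},\ -\tfrac{\gamma_0}2\partial_au_*|_{b=0},\ -\gamma'\partial_au_*\big).$$
The function $u_*$ is even, so $g$ is odd. Let $Z=(\eta,\kappa,q)$ and $\alpha$ be given by Proposition 8.2, and set
$$u=\mathcal G\big(q,\kappa-\tfrac{\gamma_0}2\eta\big)+u_* .$$
In the notation of Section 6.3,
$$
LZ=g+\sum_i\alpha_iZ_i+(\epsilon_1,\epsilon_2,\epsilon_3). \tag{9.1}
$$
The error consists of $\mathcal EZ-\frac12wc\alpha$ and of the $a$-averages removed from (6.5). Each of its terms contains a factor $O_F$.

The vectors $w$ have no bulk component. So by (6.6), $\epsilon_3$ is the bulk component of $-(L\tilde v)\,w^\dagger Z$. It is a smooth $O_F$ function of $(\theta,b)$ multiplied by a function of $\theta$ alone.

**Zero drift.** We choose $\psi$ so that
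$$
\Big\langle u+\sum_i\alpha_if_i\Big\rangle=0. \tag{9.2}
$$
For $r=0$ we have $u_*=\psi+O(\varepsilon)\|\psi\|_{H^2}$ in the norms $H^s(\mathbb T^\nu;H^2(I))$. Since $\partial_a\psi=0$, the quantities $g$, $z$ and $\alpha$ are $O(\varepsilon)\|\psi\|_{H^2}$ in the norms $|\cdot|_s$.

Thus, as a function of $\psi$, the left side of (9.2) is affine, with linear part $1+O(\varepsilon)$ on $\{\psi\in H^2(I):\psi(-h)=0\}$. A Neumann series gives $\psi$, linear in $r$, with $\|\psi\|_{H^2}\le C\|r\|_\sigma$. Consequently $z$, $\alpha$ and $u$ depend $\theta$-tamely on $r$, and $\|u\|_{2\mu}\le C\|r\|_\sigma$.

**The linearized equations.** Define
$$f=\partial_t^{-1}\Big(u+\sum_i\alpha_if_i\Big),\qquad \delta\omega_i=\frac{\alpha_i}{\varepsilon\sqrt{\xi_i}},\qquad \delta S(\vartheta(\theta,b),b)=f(\theta,b).$$
Then $\delta S$ is odd and vanishes at $b=-h$. By (9.2), $u$ is the function of Lemma 2.2.

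The first and third components of (9.1) give
$$\eta=f_a|_{b=0}+\partial_t^{-1}\epsilon_1,\qquad q=-\gamma'f_a+\partial_t^{-1}\epsilon_3 .$$
Hence
$$
\operatorname{div}(G\nabla u)+\gamma'f_a=r_1+\psi''+\partial_t^{-1}\epsilon_3. \tag{9.3}
$$
Next, differentiate
$$\partial_nu=\kappa-\tfrac{\gamma_0}2\eta+\psi'(0)-\partial_t^{-1}r_2$$
in time, and use the first two components of (9.1). At $b=0$ this gives
$$
-\partial_t\partial_nu+\sum_i\alpha_i\partial_n\partial_tf_i-\gamma_0u_a+\partial_a(Af_a)=r_2-\epsilon_2+\tfrac{\gamma_0}2\epsilon_1-\partial_a(A\partial_t^{-1}\epsilon_1). \tag{9.4}
$$

**Regularity in the depth.** Write (9.3) as $G^{bb}u_{bb}=\psi''+\mathfrak g$. Dividing by $G^{bb}$ and averaging gives
$$\psi''=\frac{\langle u\rangle''-\langle\mathfrak g/G^{bb}\rangle}{\langle1/G^{bb}\rangle},\qquad \langle u\rangle=-\sum_i\alpha_i\langle f_i\rangle .$$
The terms of $\mathfrak g$ containing $r_1$, $\epsilon_3$ or $\alpha_if_i$ are tame in $r$. For $\epsilon_3$ this uses the product form noted after (9.1).

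The other terms are smooth multiples of $u_{aa}$, $u_{ab}$, $\nabla u$ and $\partial_a\partial_t^{-1}u$. Their anisotropic orders are at most $\max(\mu+1,2\tau+2)\le2\mu-1$. Therefore, for $s>2\mu$,
$$\|u\|_s\le C_s\big(|u|_s+\|u_{bb}\|_{s-2\mu}\big)\le C_s\big(\|u\|_{s-1}+\|r\|_{s+\sigma}+\|U\|_{s+\sigma}\|r\|_\sigma\big).$$
By induction on $s$, the map $r\mapsto u$ is tame. So are $r\mapsto f$ and $r\mapsto\delta S$.

**Conclusion.** Set $\mathbf Tr=\varepsilon^{-4}(\partial_b\delta S,\delta\omega)$. The first bound in (5.2) follows.

Compare (9.3) and (9.4) with (2.2). The term $\psi''$ disappears when the $\theta$-average is subtracted from $\delta\Gamma$. Hence $d\mathcal F(U)\mathbf Tr-r$ consists of the square brackets in (2.2) and the terms containing $\epsilon_1,\epsilon_2,\epsilon_3$. Each of these is bounded in $\|\cdot\|_0$ by $C\varepsilon^{-1}\|\mathcal F(U)\|_\sigma\|r\|_\sigma$. This gives the second bound in (5.2).

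The number of operations and all the losses of derivatives were fixed in terms of $\nu$ and $\tau$. So $\sigma$ does not depend on $N$. This proves Theorem 5.1, and with it Theorem 1.1. ∎
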